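# The Noether inequality for Gorenstein minimal varieties in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Gorenstein minimal $n$-fold of general type. For odd $n$ we prove that $K_X^n\ge\frac{n+1}{n}p_g-\frac{n^2+1}{n}$, with equality for canonically polarized manifolds of arbitrarily large genus. For even $n\ge4$ we prove that $K_X^n\ge 8+\frac{4n-2}{3n-3}(p_g-n-6)$, apart from one exceptional pair of invariants. This bound is attained at two different pairs in every even dimension. Consequently the optimal Noether slopes have no limit as $n\to\infty$, which answers a question of J. A. Chen and C.-J. Lai.

## 1. Introduction

We work over $\mathbb C$. A *Gorenstein minimal $n$-fold* means a normal projective $n$-fold with canonical singularities whose canonical divisor is Cartier, nef and big. Every canonically polarized manifold is one.

### Previous results

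For surfaces, Noether's inequality says that $K^2\ge2p_g-4$. For threefolds the sharp inequality is $K^3\ge\frac43p_g-\frac{10}3$. Kobayashi [Kob] found examples with equality. M. Chen [Ch] proved the inequality for canonically polarized threefolds, Catanese–Chen–Zhang [CCZ] for smooth minimal ones, and Chen–Chen [CC] for Gorenstein minimal ones. The Gorenstein hypothesis was removed in [CCJ, CHJ].

For $n\ge4$ the known results are the following.

* If the canonical map is generically finite, then $K^n\ge2(p_g-n)$ [Kob].
* Some linear Noether inequality holds in each dimension [CJ, Corollary 5.1]. Without the Gorenstein hypothesis its slope must be doubly exponentially small [ETW]. Explicit bounds for canonical images of dimension $n-1$ or $n-2$ are in [CJL].
* In the Gorenstein case, the degree of the canonical image gives $K^n\ge p_g-n+1$; compare [CL, §6].

To my knowledge, no inequality of slope greater than $1$ was known in any dimension $n\ge4$ without a hypothesis on the canonical map, even for canonically polarized manifolds.

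Let $a_n$ be the supremum of the numbers $a$ such that $K_X^n-a\,p_g(X)$ is bounded below on Gorenstein minimal $n$-folds. Chen and Lai ask for $\lim a_n$ [CL, Question 1.3].

### New results

**Theorem A.** *Let $X$ be a Gorenstein minimal $n$-fold, with $n\ge3$ odd. Then*
$$K_X^n\ \ge\ \frac{n+1}{n}\,p_g(X)-\frac{n^2+1}{n}.$$
*For every integer $\sigma\ge1$, equality holds for some smooth $X$ with $K_X$ ample and $p_g=n\sigma+n+1$.*

*Moreover, if $K_X^n<\frac43(p_g-n)+\frac23$, then a small modification of the canonical model of $X$ is fibred over a curve, and the general fibre $F$ has $K_F$ ample and $K_F^{n-1}=1$.*

**Theorem B.** *Let $X$ be a Gorenstein minimal $n$-fold, with $n\ge4$ even. Then either $(K_X^n,p_g)=(9,n+7)$, or*
$$K_X^n\ \ge\ 8+\frac{4n-2}{3n-3}\,\bigl(p_g(X)-n-6\bigr).$$
*For every even $n\ge4$ the exceptional pair occurs, and equality is attained with $(K_X^n,p_g)=(8,n+6)$ and with $(K_X^n,p_g)=(4n+6,4n+3)$.*

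**Corollary.** *We have $a_n=1+\frac1n$ for odd $n\ge3$, and $a_n>\frac43$ for even $n\ge4$. In particular $\lim a_n$ does not exist.*

For $n=3$ the proof recovers the theorem of [CC] without using it. For even $n$, I do not determine the exact value of $a_n$.

Chen and Lai [CL, Example A] construct varieties in every dimension whose *volume* lies on the line of Theorem A. These do not conflict with Theorem B. Although that example is called minimal, the authors state that they do not claim it has a Gorenstein minimal model. In the notation of [CL, §4], its canonical divisor is negative on curves in the fibres of $\Sigma_0\to\mathbb P^1$.

### Method

The starting point is the critical case of [Ch]. There, the threefold is fibred by surfaces of volume one. The fixed part $Z$ of $|K_X|$ then has a single horizontal component, of degree one on the fibres. The missing volume is recovered from the bicanonical system, by Kawamata–Viehweg vanishing.

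We study the horizontal base locus in any codimension. If a base component has codimension $b$, adjunction bounds its canonical class above by $(b+1)K_X$ minus a term that grows with $p_g$. Nonnegativity of the sectional genus bounds it below. This step replaces the threefold Riemann–Roch count and the explicit resolutions of [Ch].

The two theorems differ because a Gorenstein fibre of odd dimension has even volume. So for even $n$ the critical fibres have volume two.

## 2. Tools

Cartier divisors and their pullbacks are denoted by the same letter. Intersection numbers are computed on any model on which all the terms are defined. We write $Y^\nu$ for the normalization of $Y$. We use three standard facts.

**(H) Hodge index.** If $N_1,\dots,N_{m-2}$ are nef divisors on a projective $m$-fold, the form $(D,E)\mapsto DEN_1\cdots N_{m-2}$ has at most one positive eigenvalue. In particular, if $F$ is isotropic and not in the kernel of this form, then $DF=0$ implies $D^2\le0$.

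**(M) Mixed degrees.** Let $L$ be an ample Cartier divisor on a normal projective $m$-fold $Y$, and let $U\ne0$ be a space of sections of $L$. On the blow-up of the base ideal write $L=M+Z$, with $M$ the free part. The numbers $\delta_i=L^{m-i}M^i$ are nonincreasing, and they are log-concave by (H). Hence $\delta_i=\delta_{i+1}>0$ implies $\delta_0=\delta_i$.

If the base locus has codimension $b$, then $\delta_0=\dots=\delta_{b-1}$. Also $\delta_{b-1}-\delta_b$ is the sum of the degrees of the base components of codimension $b$, weighted by their Samuel multiplicities [Fu, §§4.3–4.4].

In particular, suppose that $Y$ is Cohen–Macaulay and $\delta_0=\dots=\delta_{b-1}=\delta_b+1$. Then the base locus has codimension $b$ and exactly one component of that codimension. This component has degree one. At its generic point, $Y$ is regular and $U$ generates the maximal ideal.

**(D) The different.** Let $Y$ be normal and let $\Delta\ge0$ with $K_Y+\Delta$ Cartier. If a prime divisor $D$ has coefficient one in $\Delta$, then $(K_Y+\Delta)|_{D^\nu}\sim K_{D^\nu}+\mathrm{Diff}$ with $\mathrm{Diff}\ge0$ [Kol, §4.1].

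**Lemma 2.1.** *Let $B$ be a normal projective variety of dimension $m\ge1$, and let $L$ be the pullback of an ample Cartier divisor under a morphism. Suppose $B$ maps onto a curve, with fibre class $F$, and $L^{m-1}F=1$. Then*
$$K_BL^{m-1}\ge-2-(m-1)L^m .$$

*Proof.* For $L$ nef and big, this inequality is Höring's theorem that the sectional genus is nonnegative [Hö]; see also [An, Corollary 6.1].

If $L^m=0$, the fibration defined by $L$ has a smooth curve $C$ as general fibre, and $L^{m-1}\equiv aC$ for a positive integer $a$. Since $L^{m-1}F=1$, we have $a=1$. So $K_BL^{m-1}=2g(C)-2\ge-2$. ∎

**Lemma 2.2.** *Let $X$ be a normal projective Gorenstein $n$-fold, $L=K_X$ and $V=H^0(X,L)$. Let $\Sigma$ be the zero scheme of $s_1,\dots,s_b\in V$, where $b<n$. Let $Y$ be a component of $\Sigma$ of codimension $b$ along which $\Sigma$ is generically reduced. Then*
$$K_{Y^\nu}+\Delta\sim(b+1)L$$
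*for a divisor $\Delta\ge0$ with the following properties.*

(a) *Suppose $\Sigma$ has codimension $b$ and an ordinary node at the generic point of a prime divisor $B\subset Y$. Then every prime divisor of $Y^\nu$ over $B$ has coefficient one in $\Delta$.*

(b) *Suppose $V$ generates the maximal ideal of $\mathcal O_{X,Y}$ and the $s_i$ are general. The map $V\otimes\mathcal O_Y\to (I_Y/I_Y^2)\otimes L$ defines a rational map from $Y^\nu$ to the Grassmannian of rank $b$ quotients of $V$. Let $R$ be the pullback of the Plücker hyperplane $s_1\wedge\dots\wedge s_b=0$. Then $\Delta\ge R$. If $\Gamma_Y$ is the divisor obtained by blowing up $Y$, and $M$ is the free part of $|L|$, then*
$$L^{n-b}M^{b-1}\Gamma_Y=L^{n-b}Y,\qquad L^{n-b-1}M^b\Gamma_Y=L^{n-b-1}R .$$

*Proof.* The Koszul complex of the $s_i$ maps to $\mathcal O_Y$, whether or not it is exact. Apply $R\mathcal Hom(-,\omega_X)$, take cohomology in degree $b$, and restrict to $Y$. Composing with the trace map of the normalization gives
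$$\nu_*\omega_{Y^\nu}\longrightarrow\omega_Y=\mathcal Ext^b(\mathcal O_Y,\omega_X)\longrightarrow\mathcal O_Y\bigl((b+1)L\bigr).$$
This map is generically an isomorphism. It therefore induces an inclusion $\omega_{Y^\nu}\subset\mathcal O_{Y^\nu}((b+1)L)$, which defines $\Delta$.

Where $\Sigma$ is a reduced complete intersection, the map is the usual adjunction map and $\Delta$ is the conductor of $\Sigma$. The conductor of a node is reduced. This proves (a).

At the generic point of $Y$ the map is $\omega\mapsto\omega\wedge ds_1\wedge\dots\wedge ds_b$. In case (b), the maps given by two choices of the $s_i$ therefore differ by the ratio of the corresponding Plücker coordinates. So $\Delta-R$ does not depend on the choice. The divisors $R$ have no common component, so $\Delta-R\ge0$.

Finally, $\Gamma_Y$ is birational to the projectivization of the pulled-back universal quotient, and $M$ is its tautological class. This gives the two formulas. ∎

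A *pencil* is a dominant rational map to a smooth projective curve $T$ with irreducible general fibre.

**Lemma 2.3.** *Let $X$ be a Gorenstein minimal $n$-fold with $L=K_X$ ample. Let $X_1\to T$ be the normalized graph of a pencil on $X$, with general fibre $F$, and put $a=L^{n-1}F$. Assume $L^n>2a^2$.*

*Then $X_1\to X$ is small. Thus $X_1$ and $F$ have Gorenstein canonical singularities, $K_{X_1}=L$ is ample over $T$, and $K_F^{n-1}=a$. If $n$ is even, then $a$ is even.*

*Proof.* The map $X_1\to X\times T$ is finite. So an exceptional divisor of $X_1\to X$ would have a centre of codimension two. Suppose there is one.

Let $S$ be the intersection of $n-2$ general members of a very ample system $|mL|$. It has Du Val singularities, and the pencil induced on it has at least $m^{n-2}$ points of indeterminacy.

Let $F'$ be the strict transform of a general member $F_S$ on the minimal resolution of $S$. Over each point of indeterminacy, either the curves $F'$ have a base point, or $F'$ meets a $(-2)$-curve. In the second case, that curve has coefficient at least $\frac12$ in the pullback of $F_S$. So each point contributes at least $\frac12$ to $F_S^2$, and $F_S^2\ge m^{n-2}/2$. The Hodge index theorem on $S$ now gives $L^n\le2a^2$, a contradiction.

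Suppose that $\dim F=n-1$ is odd, and put $P(t)=\chi(F,tK_F)$. Taking finite differences gives
$$a=\sum_{j=0}^{n-1}(-1)^{n-1-j}\binom{n-1}{j}P\left(j+1-\tfrac n2\right).$$
Serre duality gives $P(1-t)=-P(t)$. So the terms with indices $j$ and $n-1-j$ are equal, and $a$ is even. ∎

## 3. The canonical image

### 3.1. Set-up

Let $n\ge3$. Replace $X$ by its canonical model, so that $L=K_X$ is ample. It is still Cartier, by the base point free theorem. Put
$$v=L^n,\qquad V=H^0(X,L),\qquad \lambda=\frac{4n-2}{3n-3}=\frac43+\frac{2}{3(n-1)}.$$
For $n\ge4$ we have $\frac43<\lambda\le\frac{14}9$.

All three bounds appearing in Theorems A and B are at most $\max\{1,2(p_g-n)\}$. So until the end of §6 **we assume $v<2(p_g-n)$.**

Let $W\subset\mathbb P^{p_g-1}$ be the canonical image, and put
$$d=\dim W,\qquad r=n-d,\qquad e=\deg W,\qquad h=p_g-d .$$
Then $d\ge1$, and $r\ge1$ by Kobayashi's inequality. Since $W$ is nondegenerate, $e\ge h$.

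Let $\widetilde X$ be the normalized blow-up of the base ideal of $V$, and write $L=M+Z$ on it. The map $\widetilde X\to X\times W$ is finite, so $L+M$ is ample. The mixed degrees $e_i=L^{n-i}M^i$ satisfy
$$e_0=v,\qquad e_i-e_{i+1}=L^{n-1-i}M^iZ. \tag{3.1}$$

Let $G$ be a general fibre of $\widetilde X\to W$. Then $e\,(L^rG)=e_d\le v<2e$. Hence $L^rG=1$, the fibre $G$ is irreducible, and
$$3\le h\le e=e_d\le v\le2h-3. \tag{3.2}$$
Since $L^{r-1}ZG=1$, exactly one component $\Gamma$ of $Z$ dominates $W$. It has multiplicity one, and $L^{r-1}M^d\Gamma=e$.

A *pencil of degree $k$* on $W$ is a pencil whose general member has degree $k$ in $\mathbb P^{p_g-1}$. If $d=1$, the points of $W$ form a pencil of degree one.

Such a pencil induces a pencil on $X$, with general fibre $F$. The mixed degrees $f_i=L^{n-1-i}M^iF$ satisfy
$$f_0\ge\dots\ge f_{d-1}=k,\qquad f_d=0 .$$

**Lemma 3.1.** *Suppose $W$ has a pencil of degree $k\le3$.*

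(a) *If $f_0>k$, then $v/e\ge\frac43,\ \frac98,\ \frac{16}{15}$ for $k=1,2,3$ respectively.*

(b) *If $f_0\ge4$, then $v/e\ge\frac85,\ \frac65,\ \frac{16}{15}$ for $k=1,2,3$ respectively.*

*Proof.* Let $0\le i\le d-2$ and $t=f_i/f_{i+1}$. For the form defined by $L^{n-2-i}M^i$, the class $L-tM$ is orthogonal to $F$. By (H), $e_i-2te_{i+1}+t^2e_{i+2}\le0$. Since $e_i\ge e_{i+1}$, we get
$$e_{i+1}\ge\varphi(t)\,e_{i+2},\qquad\varphi(t)=\frac{t^2}{2t-1}.$$
The function $\varphi$ is increasing for $t\ge1$. Its values at $\frac43,\frac32,2,3$ are $\frac{16}{15},\frac98,\frac43,\frac95$.

By (M), the sequence $k=f_{d-1},f_{d-2},\dots$ increases strictly until it reaches $f_0$. Its first step gives (a). For (b), multiply the inequalities along the sequence. Among increasing integer sequences from $k$ to a number at least $4$, the product is smallest for $k,k+1,\dots,4$. ∎

### 3.2. Surface sections

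Assume $d\ge2$. The next step is classical adjunction theory of surfaces.

Let $\widetilde W$ be a resolution of $W$, with hyperplane class $H$ and irregularity $q$. Cutting by general members of $|H|$ gives smooth varieties
$$\widetilde W=W_d\supset\dots\supset W_2=S\supset W_1=C.$$
By Kawamata–Viehweg vanishing, restriction identifies the groups $H^1(\mathcal O_{W_j})$ for $j\ge2$.

Let $g$ be the genus of $C$. The image of $C$ spans a $\mathbb P^h$ and has degree $e<2h$. So $H|_C$ is nonspecial by Clifford's theorem. Together with (3.2), this gives
$$h\le e-g,\qquad e\ge2g+3. \tag{3.3}$$
If $q=0$, every $W_j$ is mapped by the complete system $|H|$. In that case $h=e-g$, and $C$ is embedded.

Since $K_SH=2g-2-e<0$, the surface $S$ is birationally ruled. Successively contract the $(-1)$-curves with $HE=0$. Call the result $S_1$, and put $A=K_{S_1}+H$. If $A$ is not nef, the cone theorem gives one of two cases.

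* **(I)** $S_1$ is a $\mathbb P^1$-bundle whose fibre $\Phi$ has $H\Phi=1$.
* **(II)** $(S_1,H)=(\mathbb P^2,\mathcal O(2))$, so $e=4$ and $g=0$.

If $A$ is nef, we use the identities $AH=2g-2$ and $e=4g-4+K_{S_1}^2-A^2$. There are three cases.

* **(III)** $A\equiv0$. Then $g=1$ and $e\le9$.
* **(IV)** $A\not\equiv0$ and $A^2=0$. Then $g\ge2$. By the base point free theorem, $A$ is pulled back from the base of a ruling with $H\Phi=2$. Since $K_{S_1}^2\le8(1-q)$, we have $e\le4g+4-8q$.
* **(V)** $A$ is big. Then $g\ge2$.

In cases (II)–(V), $S$ is not covered by rational curves of $H$-degree one. So $W$ is not covered by $(d-1)$-planes. In these cases we also have $e\le4g+5$, so (3.3) gives
$$e\ge\tfrac13(4h-5). \tag{3.4}$$

In case (V), successively contract the $(-1)$-curves with $AE=0$, say $j$ of them. On the resulting surface $S_2$, the image $H_2$ of $H$ is nef, has square $e+j$, and has sectional genus $g$. Applying the cone theorem to $2K_{S_2}+H_2$ gives three subcases.

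* **(Va)** $(S_2,H_2)=(\mathbb P^2,\mathcal O(m))$ with $m\ge4$.
* **(Vb)** $S_2$ is a $\mathbb P^1$-bundle with $H_2\Phi=3$. Then $(3K_{S_2}+2H_2)^2=0$, which gives $e\le3g+6$.
* **(Vc)** $2K_{S_2}+H_2$ is nef and $K_{S_2}^2\le8$. Its product with $H_2$ gives $e\le4g-4$, and its square gives $3e\le8g+24$. Hence $5e\le14g+34$.

**Lemma 3.2.** *$W$ has a pencil of degree $1$ in case (I), of degree $2$ in case (IV), and of degree $3$ in case (Vb) if $g\ge5$. The base of the pencil has genus $q$.*

*Proof.* Suppose $q>0$. The Albanese map of $\widetilde W$ maps $S$ onto a curve and contracts $\Phi$. Through a general point, $S$ can be chosen with a general tangent plane. So the Albanese image of $\widetilde W$ is a curve. The Stein factorization is a pencil, and by Bertini's theorem its general member meets $S$ in a single fibre $\Phi$.

Suppose $q=0$. In case (I) we have $g=0$, so $W$ has minimal degree $e=h\ge3$. By the del Pezzo–Bertini classification, $W$ is a rational normal scroll, possibly a cone.

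In the other two cases put $A_j=K_{W_j}+(j-1)H$. For $j\ge3$ we have $H^1(W_j,A_j-H)=0$ by Kawamata–Viehweg vanishing. A general $\Phi$ has nef normal bundle in $W_j$, so its deformations cover $W_j$. Both $A_j-H$ and $2A_j-H$ have negative degree on $\Phi$, so they have no sections. Therefore
$$H^0(A_d)\cong H^0(A_2),\qquad H^0(2A_d)\hookrightarrow H^0(2A_2).$$

The image $\Theta\subset\mathbb P^{g-1}$ of $S$ under $|A_2|$ is a rational normal curve in case (IV). In case (Vb) it is a rational normal surface scroll of degree $g-2\ge3$. In both cases it is cut out by quadrics. By the injection above, every quadric containing $\Theta$ contains the image of $\widetilde W$ under $|A_d|$. So that image is $\Theta$. The curve $\Theta$, or the unique ruling of the surface $\Theta$, gives the pencil. ∎

**Lemma 3.3.** *In cases (II)–(V), suppose $v\le e+1$.*

(a) *We have $q=0$, and $K_W+cH\sim0$ on $W_{\rm reg}\setminus\Pi$ for some integer $c$. Here $\Pi$ is either empty or a $(d-1)$-plane.*

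(b) *If $v=e$, then $g=1$. If also $r=1$, then $n$ is even.*

*Proof.* By log-concavity, $e_0=\dots=e_{d-1}$. So by (3.1),
$$L^{n-1-i}M^iZ=0\quad(i\le d-2),\qquad L^rM^{d-1}Z=v-e\le1 .$$
Since $L+M$ is ample, any component $\Gamma_1\ne\Gamma$ of $Z$ has $L^rM^{d-1}\Gamma_1>0$. So there is at most one such component, and there is none if $v=e$. If it exists, its image in $W$ is a $(d-1)$-plane $\Pi$. Otherwise put $\Pi=\emptyset$.

Let $B$ be the image of $\Gamma$ in $X$. We have $L^{\dim B}M^{n-1-\dim B}\Gamma>0$, so $\dim B$ is $r-1$ or $r$. If $\dim B=r$, then $L^rM^{d-1}\Gamma=1$. The fibres of $\Gamma\to B$ would then map to $(d-1)$-planes covering $W$, which is excluded.

Thus $\dim B=r-1$, and $\Gamma\to B\times W$ is finite and surjective. It is birational because $L^{r-1}M^d\Gamma=e$. So it is an isomorphism over $B_{\rm reg}\times W_{\rm reg}$.

Since $X$ has rational singularities, the map $X\dashrightarrow\mathrm{Alb}(\widetilde W)$ is a morphism. Its pullback to $\Gamma$ is constant on $\{x\}\times W_{\rm reg}$ for general $x\in B$. Hence $q=0$.

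Over $B_{\rm reg}\times(W_{\rm reg}\setminus\Pi)$, the divisor $\Gamma$ equals $Z$, so it is smooth and Cartier. Hence $\widetilde X$ is smooth along it there. Write $K_{\widetilde X}=L+(c-1)\Gamma$ away from $\Gamma_1$. Adjunction gives $K_\Gamma\sim(c+1)L-cM$ on this open set. Restricting to $\{x\}\times(W_{\rm reg}\setminus\Pi)$ proves (a).

Now let $v=e$. Since $q=0$, the general curve section of $W$ is the smooth curve $C$, and so it lies in $W_{\rm reg}$. Hence $2g-2=(d-1-c)e$. By (3.3) this forces $g=1$ and $c=d-1$.

If $r=1$, then $G$ is a smooth curve in the smooth locus of $\widetilde X$. Its canonical degree is $K_{\widetilde X}G=c=n-2$, which must be even. ∎

## 4. Fibres of volume one

**Proposition 4.1.** *If $W$ has a pencil of degree one with $f_0=1$, then $v\ge e+\frac{e-2}{n}$.*

*Proof.* Since $v\ge3$, Lemma 2.3 gives a Gorenstein model $X_1\to T$. On its generic fibre the mixed degrees are $f_0=\dots=f_{d-1}=1$ and $f_d=0$.

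By (M), the base locus of $V$ on $X_1$ has a unique horizontal component $B$. It has dimension $r$ and satisfies $L^{r-1}FB=1$. The ring $\mathcal O_{X_1,B}$ is regular, and $V$ generates its maximal ideal. Put $\beta=L^rB$.

The divisor $\Gamma_B$ obtained by blowing up $B$ is birational to $B\times_TW$. Therefore
$$L^{r-1}M^d\Gamma_B=e,\qquad L^rM^{d-1}\Gamma_B=\beta .$$
Lemma 2.1, and Lemma 2.2(b) with $b=d$, give
$$-2-(r-1)\beta\ \le\ K_{B^\nu}L^{r-1}\ \le\ (d+1)\beta-e .$$
Thus $n\beta\ge e-2$. By (3.1), $v\ge e_{d-1}\ge e+\beta$. ∎

**Proof of the inequalities in Theorem A.** Let $n$ be odd, and put $x=p_g-n=h-r\ge1$. The bound to be proved is $x+\frac{x+n-1}{n}$, which is at most $\frac{4x+2}{3}$.

In cases (II)–(V), Lemma 3.3 shows that $v\ge e+1$ or $r\ge2$. Either way, (3.4) gives $v\ge\frac{4x+2}3$.

Otherwise $d=1$ or we are in case (I), so $W$ has a pencil of degree one. If $f_0>1$, Lemma 3.1 gives $v\ge\frac43h>\frac{4x+2}{3}$.

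If $f_0=1$, Lemma 2.3 gives the fibration in the last assertion of the theorem. Since $e\ge h\ge x+1$, Proposition 4.1 gives $v\ge x+1+\frac{x-1}{n}$, which is the required bound. ∎

## 5. Fibres of volume two

In this section we assume that $n\ge4$, $d\ge2$, $v\ge9$, and that $W$ has a pencil with $f_0=2$. We work on the model $f:X_1\to T$ of Lemma 2.3. Let $F_\eta$ be its generic fibre, a variety over $\mathbb C(T)$. Let $V_\eta\subset H^0(F_\eta,L)$ be the span of $V$ over $\mathbb C(T)$.

**Lemma 5.1.** *Let $U\subset H^0(F_\eta,L)$ have dimension $d+1$. Suppose it maps $F_\eta$ dominantly to a geometrically irreducible quadric $Q\subset\mathbb P^d$.*

*Then the base locus of $U$ is irreducible, of codimension $d$ and degree one. At its generic point, $U$ generates the maximal ideal, and the tangent cone of $F_\eta$ is the cone over $Q$.*

*Proof.* The mixed degrees of $U$ satisfy $2=\delta_0\ge\delta_{d-1}\ge2$ and $\delta_d=0$. So the base locus has codimension $d$.

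Choose a basis of $U$ in which $Q$ has equation $x_0^2=Q_0(x_1,\dots,x_d)$. Then $x_1,\dots,x_d$ cut out a complete intersection of degree two whose support is the base locus.

Suppose that $x_0=\sum_{i\ge1}a_ix_i$ at the generic point of some component. Since $x_1,\dots,x_d$ is a regular sequence there, $Q_0$ equals the square of the linear form $\sum\bar a_iX_i$ over the residue field. This contradicts the geometric irreducibility of $Q$.

So the complete intersection has length at least two along each component. Hence there is exactly one component, it has degree one, and the length is two. It follows that $x_0,\dots,x_d$ generate the maximal ideal.

Let $\kappa$ be the residue field. The associated graded ring has dimension $d$ and is a quotient of the $d$-dimensional domain $\kappa[X_0,\dots,X_d]/(Q)$. So the two rings are equal. ∎

**Proposition 5.2.** *In case (IV), if the pencil of degree two has $f_0=2$, then $v\ge8+\lambda(h-7)$.*

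*Proof.* Apply Lemma 5.1 to $U=V_\eta$. The closure $B\subset X_1$ of its base locus has dimension $r$, and $L^{r-1}FB=1$. Put $\beta=L^rB$.

Blowing up $B$ gives a divisor $\Gamma_B$ whose generic fibre over $B$ is $Q$. So $L^rM^{d-1}\Gamma_B=2\beta$, and (3.1) gives
$$v\ge e+2\beta .$$

Take $d-1$ general sections in $V$. They cut $Q$ in the generic fibre of the double cover $C\to T$. So their zero scheme has an ordinary node at the generic point of $B$.

Let $Y$ be the component of this zero scheme through $B$, and let $D\subset Y^\nu$ be the divisor over $B$. The function field of $D$ is $\mathbb C(B)\otimes_{\mathbb C(T)}\mathbb C(C)$. This is a field, because the generic fibre of $B\to T$ has degree one and so is geometrically integral. By Lemma 2.2(a) and (D),
$$K_{D^\nu}L^{r-1}\le d\,L^rD=2d\beta .$$

Every fibre of $B^\nu\to T$ has degree one for the relatively ample divisor $L$. So it is a prime divisor of multiplicity one. Hence the double cover $D^\nu\to B^\nu$ is branched along the fibres over the $2g+2-4q$ branch points of $C\to T$. The Hurwitz formula and Lemma 2.1 give
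$$K_{D^\nu}L^{r-1}\ge2\bigl(-2-(r-1)\beta\bigr)+2g+2-4q .$$

Comparing the two estimates gives $(n-1)\beta\ge g-1-2q$. Since $e\le4g+4-8q$, the right side is at least $\frac{e-8}{4}$. So
$$v-8\ge\frac{2n-1}{2n-2}\,(e-8).$$
Finally $h\le e-g\le\frac34e+1$, that is, $e-8\ge\frac43(h-7)$. The proposition follows. ∎

**Proposition 5.3.** *If the pencil has degree one and $f_0=2$, then $v\ge8+\lambda(e-7)$.*

*Proof.* By (M), $f_0=\dots=f_{d-2}=2$ and $f_{d-1}=1$. So the base locus of $V_\eta$ has codimension $d-1$ and a unique component of that codimension. Let $B'\subset X_1$ be its closure.

Then $\dim B'=r+1$ and $L^rFB'=1$. The ring $\mathcal O_{X_1,B'}$ is regular, and $V$ generates its maximal ideal. Let $\Gamma'$ be the divisor obtained by blowing up $B'$. Lemma 2.2(b), with $b=d-1$, gives
$$K_{B'^\nu}+\Delta_0\sim dL-R,\qquad\Delta_0\ge0. \tag{5.1}$$
Put
$$\beta'=L^{r+1}B'=L^{r+1}M^{d-2}\Gamma',\qquad \mu=L^rR=L^rM^{d-1}\Gamma' .$$
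By Lemma 2.1 and (5.1),
$$n\beta'\ge\mu-2+L^r\Delta_0. \tag{5.2}$$

Let $\mathcal E\subset f_*\mathcal O(L)$ be the subsheaf generated by $V$. It has rank $d$. It has degree $e$, because $\mathbb P(\mathcal E)\to W$ is birational. For a general point $y\in B'$ over $t\in T$, the fibre of $\Gamma'$ over $y$ maps onto a hyperplane in $\mathbb P(\mathcal E_t)$. There are two cases.

**Case 1: for general $t$, the hyperplane varies with $y$.** Then $\Gamma'$ dominates $W$ and $L^{r-1}M^d\Gamma'>0$, so $\Gamma'=\Gamma$.

For the form on $\Gamma$ defined by $L^{r-1}M^{d-2}$ we have $LF=MF=1$. So (H) gives $(L-M)^2\le0$, that is, $\beta'-2\mu+e\le0$. Hence $\mu\ge e/2$. By (3.1) and (5.2),
$$v\ge e+\mu+\beta'\ge\left(\frac32+\frac1{2n}\right)e-\frac2n\ge\lambda e-\frac12>8+\lambda(e-7).$$

**Case 2: the hyperplane depends only on $t$.** It is then defined by a line subbundle $\mathcal E_0\subset\mathcal E$. The divisor $R$ is the pullback of a divisor of degree $\mu=\deg(\mathcal E/\mathcal E_0)$ on $T$. The subbundle $\mathcal E_0$ defines an effective Cartier divisor
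$$D_0\equiv L-(e-\mu)F,$$
which has multiplicity at least two along $B'$.

*Step 1: a first bound.* Cut $D_0$ successively by $d-2$ general members of $|L|$, discarding vertical components before each cut. The intersections are proper, because the base locus on $F_\eta$ has codimension $d-1$. The resulting cycle contains $2B'$. Since $L$ is nef, $L^{n-1}D_0\ge2\beta'$. Thus
$$v\ge2(e-\mu)+2\beta'. \tag{5.3}$$
On $F_\eta$ the resulting cycle has degree two, so it equals $2B'_\eta$. In particular, the base locus of $V_\eta$ is exactly $B'_\eta$.

*Step 2: a quadric.* Choose a basis $x_0,\dots,x_{d-1}$ of $V_\eta$ such that $x_0$ spans $\mathcal E_0$. We claim that some nonzero quadratic form $Q'(x_1,\dots,x_{d-1})$ is divisible by $x_0$ on $F_\eta$.

If $d=2$, then $\operatorname{div}(x_0)=2B'_\eta$ and we take $Q'=x_1^2$.

If $d\ge3$, write $\operatorname{div}(x_0)=\sum n_iE_i$, so that $\sum n_i\deg E_i=2$. By Step 1, the map $(x_1:\dots:x_{d-1})$ from $E_i$ to $\mathbb P^{d-2}$ misses a general point, so it is not dominant. Its image has degree at most $\deg E_i$. So the image lies in a hypersurface $P_i=0$ of degree $\deg E_i$. Take $Q'=\prod P_i^{n_i}$. This proves the claim.

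Put $x_d=Q'/x_0\in H^0(F_\eta,L)$. The sections $x_0,\dots,x_{d-1}$ are algebraically independent, so $x_d\notin V_\eta$. The space $U=V_\eta+\langle x_d\rangle$ maps $F_\eta$ dominantly to the quadric $Q=\{X_0X_d=Q'\}$, which has rank at least three.

Lemma 5.1 now gives a subvariety $B\subset B'$ of dimension $r$ with $L^{r-1}FB=1$. Put $\beta=L^rB$.

*Step 3: a second bound.* Blowing up $B$ gives a divisor $\Gamma_B\ne\Gamma'$ with generic fibre $Q$ over $B$. On this fibre, $V$ induces the birational projection from the smooth point $p=(0:\dots:0:1)$. So $L^rM^{d-1}\Gamma_B=\beta$. Since $Z\ge\Gamma_B+\Gamma'$ on a common model, (3.1) gives
$$v\ge e+\mu+\beta+\beta'. \tag{5.4}$$

*Step 4: adjunction along $B$.* The $d-1$ general sections used in (5.1) define a line in $\mathbb P^d$ through $p$. This line is not in the tangent hyperplane $X_0=0$, so it meets $Q$ in two distinct rational points. Hence the zero scheme of these sections has a split ordinary node at the generic point of $B$.

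By Lemma 2.2(a), and because $R$ is vertical, $\Delta_0$ contains with coefficient one a prime divisor that maps birationally onto $B$. Apply (D) to (5.1), and then Lemma 2.1:
$$-2-(r-1)\beta\le K_{B^\nu}L^{r-1}\le d\beta-\mu .$$
So $\beta\ge\frac{\mu-2}{n-1}$. By (5.2) we have $n\beta'\ge\mu-2+\beta$, so also $\beta'\ge\frac{\mu-2}{n-1}$.

Now (5.3) and (5.4) give
$$v\ge\max\{2e-2\mu,\ e+\mu\}+\frac{2(\mu-2)}{n-1}.$$
As a function of $\mu$, the right side is smallest at $\mu=e/3$. There it equals $8+\lambda(e-6)$, which is more than we need. ∎

## 6. Proof of the inequality in Theorem B

Let $n\ge4$ be even, and suppose the inequality fails. Then
$$v<8+\lambda(h-r-6)\le8+\lambda(h-7). \tag{6.1}$$
We show that $(v,p_g)=(9,n+7)$. By Lemma 2.3, no pencil has $f_0=1$, and no pencil has $f_0=3$ if $v\ge19$.

**Case $d=1$, and case (I).** There is a pencil of degree one, and $f_0\ge2$. So $d\ge2$, and $v\ge\frac43h$ by Lemma 3.1(a). With (6.1) and $\frac43<\lambda\le\frac{14}9$, this forces $h\ge14$ and $v\ge19$.

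So $f_0\ne3$. If $f_0\ge4$, then $v\ge\frac85h$ by Lemma 3.1(b). If $f_0=2$, Proposition 5.3 applies. Both conclusions contradict (6.1).

**Case (II).** Here $h\le4\le v$, which contradicts (6.1).

**Case (III).** Here $h\le e-1$ and $e\le9$. If $e\le8$, then $8+\lambda(h-7)\le e\le v$, contradicting (6.1). If $e=9$, then (6.1) forces $h=8$, $r=1$ and $v=9$. This is the exceptional pair.

In the remaining cases $g\ge2$. So $v\ge e+1$ by Lemma 3.3. Also $v\ge h+2$, so (6.1) gives $h\ge8$ and $v\ge10$. Hence
$$v<8+\tfrac{14}{9}(h-7). \tag{6.2}$$

**Case (IV).** There is a pencil of degree two, and $e\ge\frac43(h-1)$.

If $f_0=2$, Proposition 5.2 contradicts (6.1). If $f_0\ge3$, Lemma 3.1(a) gives $v\ge\frac32(h-1)$. Then (6.2) forces $h>25$, so $v\ge19$ and $f_0\ge4$. Lemma 3.1(b) now gives $v\ge\frac85(h-1)$, contradicting (6.2).

**Case (Vb).** From $e\le3g+6$ and (3.3) we get $e\ge\frac32(h-2)$ and $h\le2g+6$. Since $v\ge e+1$, inequality (6.2) forces $h\ge17$. So $g\ge5$ and $v\ge19$.

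By Lemma 3.2 there is a pencil of degree three, and it must have $f_0\ge4$. Then
$$v\ge\tfrac{16}{15}e\ge8+\tfrac85(h-7),$$
contradicting (6.2).

**Cases (Va) and (Vc).** Put $\theta=5e-14g$. By (3.3) and (6.2),
$$e+1\le v<e+\frac{\theta-26}{9}.$$
So $\theta>35$, which excludes (Vc).

In case (Va) we have $e=m^2-j$ and $g=\binom{m-1}2$, so
$$\theta=-2m^2+21m-14-5j .$$
Therefore $m\in\{4,5,6\}$, $j\le1$ and $\theta\le41$. It follows that $v=e+1$.

Since $j\le1$, the class $H$ is very ample on $S_1$. As $q=0$, the general surface section of $W$ is $S_1$ itself, and so it lies in $W_{\rm reg}$. It contains no line other than the exceptional curve when $j=1$.

By Lemma 3.3(a), $K_{S_1}+(c-d+2)H$ is trivial outside at most one line. Pushing forward to $\mathbb P^2$ gives $(c-d+2)m=3$. This is impossible for $m\ge4$. ∎

## 7. Examples

### 7.1. The pairs $(8,n+6)$ and $(9,n+7)$

Let $n\ge4$ be even and put $b=n+1$. Consider the Fermat hypersurfaces
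$$X_{4b}\subset\mathbb P(1^4,2^{n-4},4,2b),\qquad X_{6b}\subset\mathbb P(1^3,3^{n-3},6,3b),$$
where exponents denote repeated weights. They are well formed and quasismooth, with $K=\mathcal O(2)$ and $K=\mathcal O(3)$ respectively.

Since $b$ is odd, the only nontrivial stabilizers on them have order $2$ and $3$ respectively. So $K$ is Cartier and ample. The singularities are Gorenstein quotient singularities, hence canonical. The invariants are
$$K^n=\frac{2^n\cdot4b}{2^{n-4}\cdot8b}=8,\qquad p_g=10+(n-4)=n+6,$$
and
$$K^n=\frac{3^n\cdot6b}{3^{n-3}\cdot18b}=9,\qquad p_g=10+(n-3)=n+7.$$

### 7.2. Hypersurfaces in weighted projective bundles

The remaining examples are modelled on the description of threefolds on the Noether line by Coughlan and Pignatelli [CP].

Let $P\to\mathbb P^1$ be a toric weighted projective bundle of dimension $n+1$. Its Cox coordinates are $t_0,t_1$, of the fibre class $F$, and $n+1$ fibre coordinates $w$, of classes $\alpha_w(H-u_wF)$ with $\alpha_w>0$. The class $H$ is nef if all $u_w\ge0$, and ample if all $u_w>0$.

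The fibre coordinates have no common zero, so $H^{n+1}=(\sum u_w)H^nF$. For $X\in|2b(H-\sigma F)|$ this gives
$$H^nX=2b\,(H^nF)\Bigl(\sum u_w-\sigma\Bigr). \tag{7.1}$$
In both constructions below, adjunction gives $K_X$ as the class of $X$ minus the sum of the classes of all the coordinates.

**Equality in Theorem A.** Let $n$ be odd, $b=n+2$ and $\sigma\ge1$. Choose integers $u_1,\dots,u_{n-1}\ge\sigma$ with sum $n\sigma+2$. Take fibre coordinates of classes
$$x_i\sim H-u_iF,\qquad y\sim2(H-\sigma F),\qquad z\sim b(H-\sigma F).$$
Let $X$ be the hypersurface
$$z^2=y^b+\sum_{i=1}^{n-1}c_i(t_0,t_1)\,x_i^{2b},$$
where $c_i$ is a general form of degree $2b(u_i-\sigma)$.

These monomials have no common zero, so $X$ is quasismooth by Bertini's theorem. Since $b$ is odd, $X$ avoids the points with nontrivial stabilizer. So $X$ is smooth. Adjunction gives $K_X=H|_X$, which is ample.

Here $H^nF=\frac1{2b}$, so (7.1) gives $K_X^n=(n+1)\sigma+2$. The monomials of class $H$ give
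$$p_g\ge\sum(u_i+1)=n\sigma+n+1.$$
The inequality of Theorem A gives the opposite bound on $p_g$. So $p_g=n\sigma+n+1$, and equality holds in Theorem A.

**The pair $(4n+6,4n+3)$.** Let $n\ge4$ be even, $b=n+1$ and $\sigma=1$. Take the class group with basis $N,F$, and put $H=2N+bF$. Take fibre coordinates of classes
$$s_0,s_1\sim N=\tfrac12(H-bF),\qquad x_1,\dots,x_{n-3}\sim H,\qquad y\sim2(H-F),\qquad z\sim b(H-F).$$
The fibre of $P$ is $\mathbb P(1,1,2^{n-3},4,2b)$, and $H$ restricts to $\mathcal O(2)$ on it. So $H^nF=\frac1b$.

Let $X\in|2b(H-F)|$ be defined by a general linear combination of the following monomials:

* $z^2$ and $y^b$;
* the monomials of degree $4$ in $s$ and degree $2b-2$ in $x$;
* the monomials of degree $4b$ in $s$ and degree $2bn$ in $t$.

The variety $P$ is the torus quotient of a smooth open subset of affine space. On that open set, the base locus of these monomials is $s_0=s_1=y=z=0$. Near it the base ideal is $(z^2,y^b)+(s_0,s_1)^4$.

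This monomial ideal has log canonical threshold $\frac12+\frac1b+\frac24>1$. By Bertini's theorem on a log resolution of the ideal, the general member forms a plt pair with the ambient space. So it is normal and klt.

The only nontrivial stabilizers over $X$ have order two. They occur along $s_0=s_1=0$, which has codimension two in $X$, and they act trivially on $H$. Hence $X$ is klt and $K_X=H|_X$ is Cartier, so $X$ has canonical singularities. The divisor $K_X$ is nef.

By (7.1), $K_X^n=2(2b+1)=4n+6$. The monomials of class $H$ are the $x_i$ and those of bidegree $(b,2)$ in $(t,s)$. So
$$p_g\ge(n-3)+3(b+1)=4n+3 .$$
The inequality of Theorem B gives the opposite bound. So $p_g=4n+3$, and equality holds in Theorem B.

This completes the proofs of Theorems A and B. The Corollary follows from the two inequalities and the unbounded family of examples in odd dimension. ∎
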